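\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sQ}{\mathcal{Q}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Eu}{\mathrm{Eu}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Aspherical surfaces and cuspidal curves]{Aspherical surfaces, cuspidal curves \\ and a conjecture of Liu-Maxim-Wang}
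\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In their work on the Singer-Hopf conjecture, Liu, Maxim and Wang conjectured that every aspherical complex projective manifold has nef cotangent bundle. In this paper, we show that this fails in every dimension at least two. We construct an aspherical projective surface with Gromov hyperbolic fundamental group which contains a curve of geometric genus two with four cusps. The conormal variety of this curve has negative intersection number with the zero section. Hence Maxim's versions of the Singer-Hopf conjecture for the Euler-Mather characteristic and for the Behrend function are also false.
\end{abstract}

\maketitle

\section{Introduction}

A connected manifold is {\it aspherical} if its universal cover is contractible. Among complex projective manifolds, the standard examples are abelian varieties, compact quotients of bounded symmetric domains, Kodaira fibrations, and the negatively curved manifolds of Mostow-Siu \cite{MS} and Stover-Toledo \cite{ST}. Much of the work on their topology is guided by the following problem.

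\begin{conj}[Singer-Hopf]\label{SH}
A closed aspherical manifold $X$ of real dimension $2n$ satisfies $(-1)^n\chi(X)\geq 0$.
\end{conj}

Liu, Maxim and Wang \cite{LMW} proposed an explanation for this sign in the projective case. They observed that if $\Omega^1_X$ is nef, then every conic Lagrangian subvariety of $T^*X$ has nonnegative intersection number with the zero section. By Kashiwara's index theorem, all perverse sheaves on $X$ then have nonnegative Euler characteristic. Conjectures 6.3 and 6.4 of \cite{LMW} combine into the following statement, which is recorded in this form in \cite{AMW,Ma} and studied in \cite{DP}.

\begin{conj}[Liu-Maxim-Wang]\label{cnef}
The cotangent bundle of an aspherical projective manifold is nef.
\end{conj}

Maxim isolated the numerical consequences of nefness which are relevant to Euler characteristics. We write $\Eu_Z$ for the local Euler obstruction of a variety $Z$, and $\nu_Z$ for its Behrend function.

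\begin{conj}[\cite{Ma}]\label{cmax}
Let $Z$ be an irreducible closed subvariety of an aspherical projective manifold. Then $(-1)^{\dim Z}\chi(Z,\Eu_Z)\geq 0$ and $\chi(Z,\nu_Z)\geq 0$.
\end{conj}

The first inequality, for all $Z$, says that every constructible function with effective characteristic cycle has nonnegative Euler characteristic.

In this paper we disprove both conjectures. Our main result is the following (see Section \ref{sec_surface}).

\begin{thm}\label{main}
There exists a smooth complex projective surface $X$ such that
\begin{enumerate}
\item $X$ is aspherical,
\item $\pi_1(X)$ is Gromov hyperbolic,
\item $X$ contains an irreducible curve $C$ of geometric genus two whose singularities are four ordinary cusps.
\end{enumerate}
\end{thm}

The canonical bundle of a curve of genus two has degree $2$, while the differential of the normalization map of $C$ vanishes at four points. This gives the following (see Section \ref{sec_conj}).

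\begin{cor}\label{maincor}
The cotangent bundle of $X$ is not nef, and $-\chi(C,\Eu_C)=\chi(C,\nu_C)=-2$. Conjecture \ref{cnef} and both inequalities of Conjecture \ref{cmax} fail for aspherical projective manifolds of every dimension $n\geq 2$.
\end{cor}

By (1) and (2), the surface $X$ is K\"ahler hyperbolic in the sense of Gromov \cite{Gr}. So nefness fails even within the class for which Gromov proved Conjecture \ref{SH}. If one gives up (2), the curve can be taken to be a cuspidal elliptic curve (Proposition \ref{elliptic}).

The closest earlier result is due to Y.~Wang \cite{Wa}. Using ramified covers, he found projective manifolds with Stein universal cover and non-nef cotangent bundle, which disproved \cite[Conjecture 6.3]{LMW}. Di Cerbo and Pardini \cite{DP} studied non-aspherical examples of this kind, and they singled out the aspherical case as the next question. Ramified covers of manifolds with nef cotangent bundle cannot give Theorem \ref{main}, because Maxim proved that the inequalities of Conjecture \ref{cmax} hold on all of them \cite{Ma}. Our example does not contradict Conjecture \ref{SH} or its extension to perverse sheaves \cite[Conjecture 6.2]{LMW}. It shows that effectivity of characteristic cycles does not suffice to prove them.

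Let us describe the proof. We start from the ball quotient of Hirzebruch \cite{Hi}, and choose a lattice $\Gamma'$ commensurable with it whose torsion consists of complex reflections. The quotient $Y$ of the ball by $\Gamma'$ is smooth, and the image of a certain complex geodesic $F$ is a rational curve. We obtain $X$ as an abelian cover of $Y$ branched along totally geodesic curves. The cusps appear where branch curves of orders $2$ and $3$ cross on $F$. The cover exists by a theorem of Stover and Toledo \cite{ST}, combined with a forgetful retraction onto $F$ of the kind studied by Deraux \cite{De}.

The main difficulty is asphericity. The metric induced from the ball has cone angles smaller than $2\pi$, and by Corollary \ref{maincor} no K\"ahler metric on $X$ has nonpositive curvature. In Sections \ref{sec_lattice}--\ref{sec_hull} we use congruence conditions to confine all mirrors and branch curves to convex sets which are far apart. In Section \ref{sec_fill} we show that such convex sets can be replaced by {\it arbitrary} aspherical fillings. This is in the spirit of the constructions of Gromov-Thurston \cite{GT} and Hummel-Schroeder \cite{HS}, and of Gromov's rotating families as developed in \cite{DGO}. We use the version of the latter due to Clay, Mangahas and Margalit \cite{CMM}.

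\medskip

Throughout, $\B$ is the unit ball in $\C^2$, with the invariant metric of sectional curvature in $[-4,-1]$. A {\it line} in $\B$ is a complex geodesic. It has curvature $-4$.

\section{Aspherical fillings of convex sets}\label{sec_fill}

In this section we prove a criterion for asphericity and for hyperbolicity. We fix a cocompact lattice $\Gamma\subset \mathrm{PU}(2,1)$.

\begin{defn}
Let $\Gamma'\subset\Gamma$ be a subgroup of finite index. A {\it $\rho$-separated system} for $\Gamma'$ is a $\Gamma'$-invariant family $\sQ$ of subsets of $\B$ with the following properties. Each member is the closed $1$-neighborhood of a closed convex set, distinct members are at distance at least $\rho$, and $\Gamma'$ acts freely on $\B^\circ=\B\setminus\bigcup_{Q\in\sQ}\operatorname{int}Q$.

The quotient $Y^\circ=\Gamma'\backslash\B^\circ$ is a compact manifold with $C^1$ boundary. A {\it filling} is a connected closed manifold $X=X^\circ\cup Z$, where $X^\circ$ is a finite covering space of $Y^\circ$ and $Z$ is a compact manifold glued to $X^\circ$ along $\partial Z=\partial X^\circ$.
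\end{defn}

\begin{thm}\label{fill}
There is a constant $\rho_0$, depending only on $\Gamma$, such that the following holds for every filling $X=X^\circ\cup Z$ of a $\rho$-separated system with $\rho\geq\rho_0$.
\begin{enumerate}
\item If the components of $Z$ are aspherical, then $X$ is aspherical and the components of $Z$ are $\pi_1$-injective in $X$.
\item Suppose in addition that the components of $Z$ have hyperbolic fundamental groups, and that every element of $\Gamma'$ which moves some point by at most $\rho$ preserves a member of $\sQ$. Then $\pi_1(X)$ is hyperbolic.
\end{enumerate}
\end{thm}

We first recall the group theoretic input.

\begin{thm}[{\cite[Theorem 1.6]{CMM}}]\label{spin}
There is a universal constant $L$ with the following property. Let $G$ act by isometries on a complete $\mathrm{CAT}(-1)$ space, and let $\mathcal C$ be an invariant family of closed convex subsets at mutual distances at least $1$. Assume that for all $C\neq C'$ in $\mathcal C$, every nontrivial element of the stabilizer $G_C$ moves each point of the nearest point projection of $C'$ to $C$ by more than $L$. Then the subgroup $G_0$ generated by all the $G_C$ is the free product of the $G_C$, where $C$ runs over a suitable set of representatives of the $G_0$-orbits in $\mathcal C$.
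\end{thm}

The theorem in \cite{CMM} is stated for spinning families on projection complexes. It applies here because nearest point projections between the members of $\mathcal C$ satisfy the axioms of \cite{BBF} with a universal constant, and the required spinning constant depends only on that constant (see \cite[Section 1]{BD}).

We also need two elementary facts. First, since $\Gamma$ is cocompact, there is $\mu\in(0,1)$ such that an element of $\Gamma$ which moves a point $x$ by less than $\mu$ has a fixed point within $1/2$ of $x$. So a nontrivial element of $\Gamma'$ moves every point at distance at least $1$ from $\bigcup\sQ$ by at least $\mu$. Second, let $g$ be an isometry of a $\mathrm{CAT}(-1)$ space which preserves a closed convex set $Q$ and moves all points at distance $1$ from $Q$ by at least $\mu$. Project $x$ and $gx$ to the $1$-neighborhood of $Q$ and compare with a Saccheri quadrilateral. This gives
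\begin{equation}\label{disp}
d(x,gx)\geq 2\,d(x,Q)-c\qquad\text{whenever } d(x,Q)\geq 1,
\end{equation}
where $c$ depends only on $\mu$.

\begin{prop}\label{wedge}
Let $V$ be a component of $X^\circ$. If $\rho$ is large in terms of $\Gamma$, there is a connected covering $\widehat V\to V$ which maps each boundary component homeomorphically onto its image, and such that $\widehat V$ is homotopy equivalent, relative to $\partial\widehat V$, to the space obtained by joining each component of $\partial \widehat V$ to a base point by an arc.
\end{prop}

\begin{proof}
Let $G=\pi_1(V)$. The universal cover $\widetilde V$ is a covering space of a component of $\B^\circ$. Each component $B$ of $\partial\widetilde V$ covers a component of $\partial Q$ for some $Q\in\sQ$. Nearest point projection retracts $\B^\circ$ onto $\partial Q$, so $B$ is simply connected.

For each $B$ take a separate copy $Q_B$ of the corresponding $Q$, and attach it to $\widetilde V$ by the covering map $B\to\partial Q$. Give the resulting space $H$ the path metric. It is complete, and $G$ acts on it by isometries. Near a point of the image of $B$, the space $H$ consists of copies of a small ball $U\subset\B$ glued along the convex set $U\cap Q$. By Reshetnyak's gluing theorem \cite[II.11.3]{BH}, $H$ is locally $\mathrm{CAT}(-1)$. It is simply connected by van Kampen's theorem, hence it is $\mathrm{CAT}(-1)$ and contractible. The Mayer-Vietoris sequence now gives
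\begin{equation}\label{MV}
\textstyle\bigoplus_B H_k(B,\Z)\cong H_k(\widetilde V,\Z)\qquad\text{for all } k\geq 1.
\end{equation}

The sets $Q_B$ are convex in $H$ and at mutual distances at least $\rho$. Let $g\neq1$ lie in the stabilizer $G_B$, and let $x$ be at distance $1$ from $Q_B$. The open unit ball about $x$ lies in $\widetilde V$ and maps homeomorphically to a ball in $\B$. If $g$ has trivial image in $\Gamma'$, it therefore moves $x$ by at least $1$. Otherwise it moves $x$ by at least $\mu$. By \eqref{disp}, Theorem \ref{spin} applies to the closed $\rho/3$-neighborhoods of the $Q_B$ when $\rho$ is large. So the subgroup $G_0$ generated by the $G_B$ is the free product of the $G_B$, with $B$ in a set $I$ of representatives of the $G_0$-orbits.

Put $\widehat V=G_0\backslash\widetilde V$. Its boundary components are the $G_B\backslash B$ with $B\in I$, and each of them maps homeomorphically to a component of $\partial V$. Let $W$ be obtained by joining them to a base point by arcs. Paths in $\widetilde V$ from a base point to the $B\in I$ define a map $W\to\widehat V$, which is the identity on $\partial\widehat V$ and an isomorphism on $\pi_1$. The universal cover of $W$ is a tree of spaces containing each component of $\partial\widetilde V$ exactly once. By \eqref{MV} and Whitehead's theorem, $W\to\widehat V$ is a homotopy equivalence.
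\end{proof}

\begin{proof}[Proof of Theorem \ref{fill}]
(1) Let $B_j$ be the components of $\partial X^\circ$. Let $Z_j$ be the covering of the adjacent component of $Z$ which corresponds to the image of $\pi_1(B_j)$. It is aspherical, and $B_j\to Z$ lifts to $Z_j$. For a component $V$ of $X^\circ$, form $V^+$ by attaching the mapping cylinders of $B_j\to Z_j$ for all $B_j\subset V$. The covering $\widehat V$ extends to a covering of $V^+$, which by Proposition \ref{wedge} is homotopy equivalent to a wedge of copies of the $Z_j$. Hence $V^+$ is aspherical and each $Z_j$ is $\pi_1$-injective in it. Now $X$ is homotopy equivalent to a graph of spaces, whose vertex spaces are the $V^+$ and the components of $Z$, and whose edge spaces are the $Z_j$. All these spaces are aspherical and all edge maps are $\pi_1$-injective. This proves (1).

(2) Let $g$ be the metric on $\partial X^\circ$, and extend it to a metric on $Z$. For a large integer $t_0$, rescale $Z$ by $e^{-t_0}$, and insert between $Z$ and $X^\circ$ the collar $\partial X^\circ\times[-t_0,0]$ with the metric $dt^2+e^{2t}g$. This defines a length metric on $X$. By (1), each component $\widetilde Z$ of the preimage of $Z$ in $\widetilde X$ is simply connected. We choose $t_0$ so large that every $\widetilde Z$ is $1$-hyperbolic.

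Consider the model space $M=\widetilde Z\cup(\partial\widetilde Z\times[-t_0,\infty))$. For $t\geq0$ its metric is pulled back from $\B\setminus\operatorname{int}Q=\partial Q\times[0,\infty)$, where $t$ is the distance to $Q$. We put $t=-t_0$ on $\widetilde Z$. Vertical projection down to level $k$ does not increase lengths, and it multiplies the length of a path at level $j\geq k$ by at most $2e^{k-j}$.

We claim that a loop in $M$ of length at most $l$, where $l\geq1$ is an integer, can be filled by $O(l)$ cells of diameter $O(1)$, with universal constants. At the cost of $l$ cells, we may assume that the loop consists of horizontal arcs at integer levels, of total length at most $l$, and of $O(l)$ vertical unit segments. Push the loop down one level at a time, starting from the top. Let $l_k$ be the horizontal length at level $k$ once everything above has been pushed to that level. The contraction estimate gives $\sum_k l_k\leq 4l$. Suppose there are $v_k>0$ vertical segments between levels $k-1$ and $k$. Then the next push costs at most $l_k+v_k$ cells. If $v_k=0$, the whole loop lies at level $k$. In that case either the push costs at most $2l_k$ cells, or $l_k<1$ and one cell fills the loop. Any remaining loop lies in $\widetilde Z$ and has length at most $l$, so it needs $O(l)$ cells. This proves the claim. By \cite[III.H.2.9]{BH}, $M$ is $\delta$-hyperbolic for a universal $\delta$, and we may assume that $\B$ is $\delta$-hyperbolic too.

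Finally, consider a ball of radius $\rho/20$ in $\widetilde X$. The part $t<\rho/2$ of each model $M$ embeds in $\widetilde X$. If the center of the ball lies in such a part and has $t\leq\rho/4$, the ball is isometric to a ball in $M$. Otherwise the center lies over a point $x\in\B$ at distance at least $\rho/4$ from $\bigcup\sQ$. By \eqref{disp} and the assumption on $\Gamma'$, every nontrivial element of $\Gamma'$ moves $x$ by at least $\rho/2-c>2\rho/5$. So the ball is isometric to a ball in $\B$. A simply connected length space whose balls of some radius greater than $10^7\delta$ are all $\delta$-hyperbolic is hyperbolic \cite[Theorem A.1]{Co}. Hence $\widetilde X$ and $\pi_1(X)$ are hyperbolic when $\rho$ is large.
\end{proof}

\section{Hirzebruch's lattice}\label{sec_lattice}

In this section we recall the uniformization of the quintic del Pezzo surface, and we choose the lattice $\Gamma$.

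Let $\zeta=e^{2\pi i/5}$, $\sO=\Z[\zeta]$ and $\fp=(1-\zeta)$. Then $\sO$ is a principal ideal domain, $\sO/\fp=\FF_5$ and $\fp^4=5\sO$. Equip $\Lambda=\sO^3$ with the unimodular Hermitian form
\[
\ip{x}{y}=x_1\bar y_1+x_2\bar y_2-\tfrac{\sqrt5-1}{2}\,x_3\bar y_3 .
\]
It has signature $(2,1)$, and its conjugate under $\zeta\mapsto\zeta^2$ is positive definite. So it is anisotropic over $\Q(\zeta)$, and its unitary group $U=U(\Lambda)$ acts properly and cocompactly on $\B$. A positive vector $a$ defines a line $L_a=\PP(a^\perp)\cap\B$. A {\it root} is a vector $v\in\Lambda$ with $\ip vv=1$. Its line $L_v$ is called a {\it mirror}. It is the fixed set of the reflection
\[
\sigma_v(x)=x+(\zeta-1)\ip xv v ,
\]
which lies in the principal congruence subgroup $U(\fp)$.

\begin{thm}[{\cite{Hi,DM,YY}; see also \cite[Section 6]{Ko}}]\label{unif}
The quotient $U(\fp)\backslash\B$ is the quintic del Pezzo surface $\overline M_{0,5}$. The quotient map is ramified exactly along the mirrors, with index $5$, and their images are the ten boundary curves $D_{ij}$. Modulo the scalars $\mu_5$, the stabilizer of a point is generated by the reflections in at most two orthogonal roots. Two mirrors $L_v$ and $L_w$ have the same image if and only if $v\equiv\pm w$ modulo $\fp$.
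\end{thm}

Fix a root $e$ whose mirror $F=L_e$ lies over $D_{12}$. The other mirrors meeting $F$ are orthogonal to it, and they lie over the three disjoint curves $D_{34}$, $D_{35}$, $D_{45}$. We say that roots and mirrors over these curves have {\it type} $0$, $1$, $\infty$, respectively. Distinct mirrors of these types are disjoint. Fix roots $v_0,v_1,v_\infty$ of the three types which are orthogonal to $e$. On $e^\perp\subset\Lambda/\fp\Lambda$ the form is equivalent to $x^2+3y^2$, whose unit vectors are $\pm(1,0)$, $\pm(2,2)$, $\pm(2,-2)$. Therefore every root $v$ with $\ip ve\in\fp$ has one of the three types, and for two such roots
\begin{equation}\label{types}
\ip vw\equiv\pm1 \ \text{ if the types agree},\qquad \ip vw\equiv\pm2\ \text{ otherwise}\pmod{\fp}.
\end{equation}

The map $\overline M_{0,5}\to\overline M_{0,4}=\PP^1$ forgetting the first point has $D_{12}$ as a section. Its singular fibers are $D_{34}+D_{25}$, $D_{35}+D_{24}$ and $D_{45}+D_{23}$, which we place over $0$, $1$ and $\infty$. Let $\tau:\B\to\PP^1$ be the induced map. Then $\tau|_F$ is the quotient map by a triangle group $\Delta$ of type $(5,5,5)$. The fibers of $\tau$ over $0,1,\infty$ have multiplicity $5$. So $\tau$ lifts to a retraction $\B\to F$, which is equivariant for a homomorphism
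\[
\vartheta:U(\fp)\to\Delta .
\]
On the stabilizer of $F$, the homomorphism $\vartheta$ is given by the action on $F$. We can also write $\tau=s^5$ for a holomorphic map $s:\B\to\PP^1$. We define
\[
\Gamma=\{g\in U \mid g\equiv\sigma_{v_1}^j \bmod \fp^2\text{ for some }j\}.
\]
This congruence subgroup contains $\sigma_v$ for every root $v$ of type $1$.

\begin{lemma}\label{gamma}
Let $P$ be the stabilizer of $F$ in $\Gamma$.
\begin{enumerate}
\item Every element of $\Gamma$ with a fixed point in $\B$ is a power of $\sigma_v$ for a root $v$ of type $1$. In particular $\Gamma$ acts faithfully, and $\Gamma'\backslash\B$ is smooth for every subgroup $\Gamma'\subset\Gamma$.
\item The map $s$ is $\Gamma$-invariant.
\item The group $P$ fixes $e$, the map $s$ induces an isomorphism $P\backslash F\cong\PP^1$, and $\vartheta$ maps $P$ isomorphically onto a subgroup of index $5$ in $\Delta$.
\end{enumerate}
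\end{lemma}

\begin{proof}
For $g\in U(\fp)$, let $\dot g$ be the endomorphism $(g-1)/(\zeta-1)$ of $\Lambda/\fp\Lambda$. Then $g\mapsto\dot g$ is a homomorphism with kernel $U(\fp^2)$, and $\dot\sigma_v=\ip{\cdot}{v}v$.

(1) Write $g=\zeta^a\sigma_v^b\sigma_w^c$ with orthogonal roots $v,w$. Complete them to an orthogonal basis $v,w,u$ of $\Lambda/\fp\Lambda$. The discriminant is $3$, so $\ip uu$ is not a square. In this basis $\dot g$ is diagonal, with entries $a+b$, $a+c$, $a$. It is also a multiple of $\ip{\cdot}{v_1}v_1$, and $u$ is not proportional to $v_1$. So $a=0$, at most one of $b,c$ is nonzero, and the corresponding root is congruent to $\pm v_1$. Mirrors of type $1$ are disjoint, so every nontrivial point stabilizer is generated by one reflection.

(2) The $\dot\sigma_v$ span the six-dimensional space of self-adjoint endomorphisms. Indeed, a quadratic form which vanishes on all roots has three zeros on each projective line $\PP(v^\perp)$. So it vanishes on all ten of these lines, and it is zero. Thus $U(\fp)/\mu_5U(\fp^2)$ is abelian of order at least $5^5$. Since $H_1(M_{0,5},\Z)=\Z^5$ is generated by meridians, the abelianization of $U(\fp)/\mu_5$ is $(\Z/5)^5$. Hence the character $g\mapsto (s\circ g)/s$ is trivial on $U(\fp^2)$. It is trivial on $\sigma_{v_1}$ because $s$ is finite and nonzero on $L_{v_1}$.

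(3) Let $P_0\subset P$ be generated by the $\sigma_v$ with $v$ of type $1$ orthogonal to $e$. It fixes $e$. Its image in $\Delta$ is generated by all rotations about the points over $1$. This subgroup has index $5$, it is the stabilizer of $s|_F$, and $s|_F$ is its quotient map. By (1), $P$ acts faithfully on $F$, and by (2) it preserves $s$. So $P=P_0$.
\end{proof}

\section{Sparse arrangements of lines}\label{sec_sparse}

In this section we construct an arrangement of lines which will contain the mirrors of $\Gamma'$ and the branch locus. We then describe the places where two of these lines come close to each other.

A {\it vertex} of $F$, or of a translate of $F$, is a point where another mirror crosses it. Fix $\eps=1/m$, where $m$ is an integer so large that the following two conditions hold.
\begin{enumerate}
\item[(E1)] Every nonzero element of $\sO$ whose conjugates all have modulus at most $1+2\eps^2$ is a root of unity.
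\item[(E2)] The discs $|z|\leq3\eps$ about the vertices of $F$, each taken in a unit disc coordinate centered at its vertex, are pairwise disjoint.
\end{enumerate}
Condition (E1) can be achieved by Kronecker's theorem, because only finitely many elements of $\sO$ have all their conjugates of modulus at most $2$.

All levels $N$ below are positive multiples of $5m^2$. Put
\[
\Gamma_N=\{\gamma\in\Gamma\mid \gamma e\equiv e \bmod N\Lambda\}.
\]
This is a congruence subgroup containing $P$.

\begin{defn}
A {\it straight vector} of level $N$ is a root $a$ with $\ip ae\in N\sO$. A {\it tilted vector} of level $N$ and type $i\in\{0,\infty\}$ is a vector $\gamma(v_i+\eps e)$ with $\gamma\in\Gamma_N$. We put $\eps(a)=0$ for straight vectors and $\eps(a)=\eps$ for tilted vectors. The set of lines defined by all these vectors is denoted by $\sL(N)$.
\end{defn}

The set $\sL(N)$ is $\Gamma_N$-invariant, and $\sL(N')\subset\sL(N)$ when $N$ divides $N'$. Its vectors satisfy
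\begin{equation}\label{cong}
\ip ae\equiv\eps(a)\quad\bmod (N/m)\sO .
\end{equation}
We will repeatedly use the following finiteness property.
\begin{enumerate}
\item[(F)] For each $r$, there are only finitely many $U$-orbits of pairs or triples of vectors in $\frac1m\Lambda$, of norm $1$ or $1+\eps^2$, whose lines meet a common ball of radius $r$.
\end{enumerate}
Indeed, the ball can be moved into a fixed compact set, and the vectors are then bounded in both complex embeddings. For the same reason, $\sL(N)$ is locally finite.

\begin{lemma}\label{cross}
If two distinct lines of $\sL(N)$ meet, then one is straight, the other is tilted, and they have the same type.
\end{lemma}

\begin{proof}
Straight lines are pairwise disjoint. So after applying $\Gamma_N$ we may assume that the first vector is $a=v_i+\eps e$. Let $b$ be the second. Since the lines meet, the Cauchy-Schwarz inequality holds for $a,b$ in both embeddings.

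If $b$ is straight, then $\ip ba$ lies in $\sO$ and is congruent to $\ip b{v_i}$ modulo $\fp$. By \eqref{types} it is nonzero, and by (E1) it is a root of unity. So it is congruent to $\pm1$, and $b$ has type $i$.

Now let $b=\gamma(v_j+\eps e)$. The number $\alpha=\ip ba-\eps^2$ lies in $\sO$ and is congruent to $\ip{\gamma v_j}{v_i}$ modulo $5$. As before, $\alpha$ is a root of unity and $j=i$. Then $\alpha\equiv1$ modulo $\fp$, so $\alpha=\zeta^k$. For $x=\gamma v_i-\zeta^kv_i$, the numbers $\ip xe$, $\ip x{v_i}$ and $\ip xx$ lie in $\fp^4$. The orthogonal complement of $e$ and $v_i$ in $\Lambda$ is unimodular of rank one, so $x\in\fp^2\Lambda$. In the notation of the proof of Lemma \ref{gamma}, this says that $\dot\gamma v_i=kv_i$. The image of $\dot\gamma$ lies in $\FF_5v_1$, so $\zeta^k=1$. Then $b-a$ is isotropic, and $b=a$, a contradiction.
\end{proof}

\begin{defn}
An {\it $N$-axis} is a mirror $L_n$ with $n\in\sO e+N\Lambda$. A line is {\it attached} to this axis if it is of the form $L_y$ or $L_{y+\eps n}$, where $n$ is some root defining the axis and $y$ is a root orthogonal to $n$.
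\end{defn}

If $n\equiv ce$ modulo $N$, then $|c|^2\equiv1$. So $e\in\sO n+N\Lambda$, and $n\equiv\pm e$ modulo $\fp$. By Theorem \ref{unif}, every axis is a $U(\fp)$-translate of $F$. An attached line meets the axis at a vertex. In suitable ball coordinates $(z,w)$ centered at that vertex, the axis is $w=0$, and the attached line is $z=0$ or $z+\eps w=0$.

\begin{lemma}\label{near}
Let $r>0$. If $N$ is large, then distinct $N$-axes are at distance greater than $r$, and every line of $\sL(N)$ within distance $r$ of an $N$-axis is attached to it.
\end{lemma}

\begin{proof}
By (F), the inner products below lie in a finite set independent of $N$. So for large $N$ the congruences that they satisfy are equalities.

For two axes $L_n$, $L_{n'}$ within distance $r$ we have $|\ip n{n'}|^2\equiv1$. Hence $n-\ip n{n'}n'$ is isotropic, and the axes coincide. For a straight vector $a$ near $L_n$ we have $\ip an\equiv0$, hence $a\perp n$.

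Let $a=\gamma(v_i+\eps e)$ be tilted, and write $n\equiv c\gamma e$. Then $\beta=\ip{ma}{n}\equiv\bar c$, so $|\beta|^2=1$. After replacing $n$ by $\beta n$, we have $n\equiv\gamma e$ and $\ip an=\eps$. So $a-\eps n=\gamma v_i+\eps(\gamma e-n)$ lies in $\Lambda$, and it is a root orthogonal to $n$.
\end{proof}

\begin{lemma}\label{force}
Let $r>0$ and let $N_1$ be a level. The following hold for all sufficiently divisible $N$.
\begin{enumerate}
\item If two distinct straight lines of $\sL(N)$ are within distance $r$, then the line orthogonal to both is an $N_1$-axis.
\item If $\gamma\in\Gamma_N$ has infinite order and moves some point by at most $r$, then it preserves an $N_1$-axis.
\item Let $a_1,a_2,a_3$ be straight or tilted vectors of level $N$ whose lines meet a common ball of radius $r$, with $a_1,a_2$ linearly independent. Then either the three lines are attached to a common $N_1$-axis, or $a_3=\lambda_1a_1+\lambda_2a_2$ with $\eps(a_3)=\lambda_1\eps(a_1)+\lambda_2\eps(a_2)$.
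\end{enumerate}
\end{lemma}

\begin{proof}
In each part the data fall into finitely many $U$-orbits, independently of $N$. We write $b$ for a positive integer depending only on these orbits.

In (1), let $\phi:\Lambda\to\sO^2$ be given by the inner products with the two roots. In (2), let $\phi=\gamma-1$. In both cases $\phi(e)$ is divisible by $N$. If $b$ kills the torsion of the cokernel of $\phi$, it follows that $e\in\ker\phi+(N/b)\Lambda$. In particular $\ker\phi\neq0$. In fact $\ker\phi=\sO n$ for a positive vector $n$. In (1) this holds because the two lines are disjoint and the form is anisotropic. In (2) it holds because $\gamma$ would have finite order if it fixed a negative vector or a plane. So $1\equiv|c|^2\ip nn$ modulo $N/b$ for some $c\in\sO$. If $N/b$ is divisible by $N_1$ and by $\ip nn$, then $\ip nn$ is a totally positive unit of $\Z[\frac{1+\sqrt5}2]$. Such a unit is a square, so we can rescale $n$ to be a root. Then $L_n$ is the required $N_1$-axis.

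In (3), suppose first that the three vectors are independent. Define $n$ by $\ip{a_i}n=\eps(a_i)$ for $i=1,2,3$. By \eqref{cong}, $e-n\in(N/b)\Lambda$. So $n\in\Lambda$ and $\ip nn\equiv1$ modulo $N/b$, which forces $\ip nn=1$ for large $N$. Thus $L_n$ is an $N_1$-axis. Each $a_i-\eps(a_i)n$ is a root orthogonal to $n$, as in Lemma \ref{near}. If instead $a_3=\lambda_1a_1+\lambda_2a_2$, then $\eps(a_3)-\lambda_1\eps(a_1)-\lambda_2\eps(a_2)$ lies both in $(N/b)\sO$ and in a fixed finite set. So it vanishes for large $N$.
\end{proof}

We can now describe the arrangement at a given scale.

\begin{prop}\label{cores}
For every $R>0$ there are levels $N_1\mid N_2$ and a $\Gamma_{N_2}$-invariant family of closed convex subsets of $\B$, called cores, with the following properties. Write $\sL=\sL(N_2)$.
\begin{enumerate}
\item Every $N_1$-axis is a core, and the lines of $\sL$ meeting it are attached to it. Any other core is either a point where two lines of $\sL$ cross, or a compact subset of a line which is orthogonal to all lines of $\sL$ meeting the core.
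\item Distinct cores are at distance greater than $R$. A line of $\sL$ within distance $R$ of a core meets it. Two distinct lines of $\sL$ within distance $R$ meet a common core.
\item An element of infinite order in $\Gamma_{N_2}$ which moves some point by at most $R$ preserves a core.
\end{enumerate}
\end{prop}

\begin{proof}
Consider independent vectors $a_1,a_2$ as in (F) whose lines are within distance $R$. Let $W$ be their span over $\Q(\zeta)$, and let $\phi$ be a linear form on $W$ with $\phi(a_1)=\eps$ and $\phi(a_2)\in\{0,\eps\}$. The set
\[
\Sigma=\{a\in W\cap\tfrac1m\Lambda\mid \ip aa\in\{1,1+\eps^2\},\ \phi(a)\in\{0,\eps\}\}
\]
is finite. Indeed, $\phi(a)$ determines the component of $a$ orthogonal to the one-dimensional space $\ker\phi$, and then $\ip aa$ bounds the other component in both embeddings. Let $x$ be the point of $L_{a_1}$ closest to $L_{a_2}$. If $W$ is definite, all lines $L_a$ with $a\in\Sigma$ pass through $x$, and we call $x$ their foot. Otherwise they are all orthogonal to the line defined by the plane $W$, and their feet are their intersections with that line. By (F), there is a constant $R_1$, depending only on $R$ and $m$, such that all feet lie within $R_1$ of $x$.

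Put $r=10(R+R_1)$. Choose $N_1$ by Lemma \ref{near}, and then a multiple $N_2$ by Lemma \ref{force}. Call a pair of distinct lines of $\sL$ {\it exceptional} if they are within distance $R$ and are not attached to a common $N_1$-axis. By Lemma \ref{force}(1), one of them is tilted. So the previous paragraph applies, with $\phi(a_i)=\eps(a_i)$. By Lemma \ref{force}(3), every line of $\sL$ meeting the ball $B(x,r)$ has its vector in $\Sigma$. We attach to the pair the convex hull of the feet of these lines. It lies within $R_1$ of $x$. The cores are these convex hulls together with the $N_1$-axes.

Suppose that the core of an exceptional pair is within distance $R$ of an axis. Then both lines of the pair are attached to that axis by Lemma \ref{near}, which is impossible. Suppose that the cores of two exceptional pairs are within distance $R$. Then the lines meeting either core meet the ball of radius $r$ used to define the other. So the two sets of lines agree, and the cores coincide. The remaining assertions follow directly from the construction and from Lemmas \ref{near} and \ref{force}(2).
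\end{proof}

\section{Convex hulls and their branched covers}\label{sec_hull}

In this section we enclose the arrangement in a separated system, and we compute the homotopy type of the fillings which come from branched covers. We keep the notation of Proposition \ref{cores}, and from now on an {\it axis} means an $N_1$-axis. Let $T$ denote a connected component of the union of all cores and all lines of $\sL$. Distinct components are at distance at least $R$.

\begin{lemma}\label{hull}
There is a constant $\kappa$, depending only on $m$, such that for all large $R$ the closed convex hull of each component $T$ lies within distance $\kappa$ of $T$.
\end{lemma}

\begin{proof}
Two points of $T$ are joined by a piecewise geodesic path in $T$ which alternates between lines and cores, without backtracking. Segments in cores may be trivial. Apart from the first and last, the segments in lines have length greater than $R$.

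Each portion of the form line, core, line is a $(1,c)$-quasi-geodesic, with $c$ depending only on $m$. If the middle segment is longer than a universal constant, this holds because the two angles are at least $\pi/4$. Otherwise, by (F), the two lines and the two turning points form one of finitely many configurations up to isometry. In each of them the lines have no common ideal point, because the form is anisotropic, and the claim follows by compactness.

By the local-to-global property of quasi-geodesics and the Morse lemma, $T$ is uniformly quasi-convex when $R$ is large. In pinched negative curvature, the convex hull of a quasi-convex set lies in a uniform neighborhood of it \cite[Section 2.5]{Bo}.
\end{proof}

Let $Q_T$ be the closed $1$-neighborhood of the closed convex hull of $T$. Note that
\begin{equation}\label{mirrors}
\sigma_v\in\Gamma_{5N}\quad\text{implies that $v$ is a straight vector of level $N$.}
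\end{equation}
So for every subgroup $\Gamma'\subset\Gamma_{5N_2}$ of finite index, the sets $Q_T$ form an $(R-2\kappa-2)$-separated system.

\begin{lemma}\label{lift}
Let $f:A'\to A$ be a proper map with finite fibers between locally compact metric spaces, which is a covering over an open set $A^\circ$. Assume that each point of $A'$ has arbitrarily small neighborhoods whose intersection with $f^{-1}(A^\circ)$ is nonempty and connected. Let $B\subset A$, and let $h_\lambda:A\to A$, $0\leq\lambda\leq1$, be a homotopy with
\[
h_1=\mathrm{id},\qquad h_0(A)\subset B,\qquad h_\lambda(B)\subset B,\qquad h_\lambda(A^\circ)\subset A^\circ\ \text{ for }\lambda>0 .
\]
Then the inclusion $f^{-1}(B)\subset A'$ is a homotopy equivalence.
\end{lemma}

\begin{proof}
It suffices to lift $h_\lambda\circ f$ to a homotopy of $A'$ which is the identity at $\lambda=1$. The lift exists on $f^{-1}(A^\circ)\times(0,1]$. Given $(x,\lambda)\in A'\times[0,1]$, the preimage of a small neighborhood of $h_\lambda(f(x))$ is a disjoint union of small neighborhoods of the points of the fiber. By connectedness, the lift takes values in only one of them near $(x,\lambda)$. So it extends continuously.
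\end{proof}

\begin{prop}\label{spine}
Let $R$ be large in terms of $m$. Let $\Gamma'\subset\Gamma_{5N_2}$ have finite index, and put $Y=\Gamma'\backslash\B$. Let $f:X\to Y$ be a finite morphism from a smooth surface, \'etale outside the images of the lines of $\sL$. Let $Z\subset X$ be the preimage of the image of $\bigcup Q_T$. Then each component of $Z$ is homotopy equivalent to a finite wedge of circles and compact Riemann surfaces. Each of these Riemann surfaces is the normalization of an irreducible curve in $X$ lying over an axis or over a line of $\sL$.
\end{prop}

\begin{proof}
Fix $T$, with stabilizer $S\subset\Gamma'$. The quotient $S\backslash Q_T$ embeds in $Y$. Pull back $f$ along the nearest point retraction $S\backslash\B\to S\backslash Q_T$. We get a finite cover $X_T\to S\backslash\B$, branched only over the lines of $\sL$ in $T$, and $X_T$ deformation retracts onto $f^{-1}(S\backslash Q_T)$. We compute the homotopy type of $X_T$ by cutting $\B$ into pieces.

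\smallskip
\noindent{\it Step 1: the pieces.} Let $K\subset T$ be a core, and let $\ell\in\sL$ meet $K$ at $p$. Choose ball coordinates with $p=0$ and $\ell=\{z=0\}$, so that $w$ is the orthogonal projection to $\ell$. For a constant $b<1$ put
\[
I_{K,\ell}=\{|w|\leq b\},\qquad O_{K,\ell}=\{|w|\geq b\}.
\]
We call their intersection a wall. As $b\to1$, the set $O_{K,\ell}$ converges to the ideal circle of $\ell$ in these coordinates. So we can choose $b$, depending only on $m$, with the following property. For each $K$, the sets $O_{K,\ell}$ are pairwise disjoint and locally finite, and each of them misses $K$ and the other lines through $K$. For two lines through the same point of $K$, this holds because their ideal circles are disjoint and there are finitely many configurations. For lines through different points, we compare the projections to the line containing $K$. These are disjoint by (E2) if $K$ is an axis. In the remaining case they are disjoint because, by (F), the distance between disjoint lines of $\sL$ is bounded below in terms of $m$.

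For fixed $\ell$ and large $R$, the sets $I_{K,\ell}$ are at mutual distances at least $1$. Consider the incidence graph of the cores and lines in $T$. Regard $O_{K,\ell}$ as the far side of the edge $(K,\ell)$ seen from $K$, and $I_{K,\ell}$ as its far side seen from $\ell$. At each vertex of the graph the far sides are disjoint. Hence they are strictly nested along any path without backtracking, and the walls recede by at least $1$ every two steps. So the graph is a tree, the walls are disjoint and locally finite, and they cut $\B$ into the pieces
\[
\Pi_K=\bigcap_\ell I_{K,\ell},\qquad \Pi_\ell=\bigcap_K O_{K,\ell}.
\]
Among the lines of $\sL$ in $T$, the piece $\Pi_\ell$ meets only $\ell$. The piece $\Pi_K$ meets only the lines through $K$, each in a disc. The group $S$ permutes the pieces, with finitely many orbits.

\smallskip
\noindent{\it Step 2: the pieces $\Pi_\ell$.} The homotopy $(z,w)\mapsto(\lambda z,w)$ commutes with the stabilizer of $\ell$, and it preserves $\Pi_\ell$ and its walls. By Lemma \ref{lift}, we can replace the preimages of $\Pi_\ell$ and of its walls by the preimages of their intersections with $\ell$. So $X_T$ is homotopy equivalent to the space obtained by gluing the preimages of the $\Pi_K$ to the compact curves lying over the lines $\ell$, along the preimages of the discs $\ell\cap\Pi_K$. The cover of such a disc is branched at most over its center, so its components are contractible. Up to homotopy, $X_T$ therefore consists of these compact curves and the preimages of the $\Pi_K$, joined by finitely many arcs.

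\smallskip
\noindent{\it Step 3: the pieces $\Pi_K$.} Let $S_K$ be the stabilizer of $K$. In the product coordinates $(z/\sqrt{1-|w|^2},w)$, retract each $O_{K,\ell}$ onto its wall, radially in $w$. This is an $S_K$-equivariant deformation retraction of $\B$ onto $\Pi_K$, which preserves the lines through $K$ and their complement. By pulling back along it, we replace the preimage of $\Pi_K$ by a cover $X_K$ of $S_K\backslash\B$ branched over these lines.

If $K$ is a point, apply Lemma \ref{lift} to the scaling centered at $K$. It shows that the components of $X_K$ are contractible.

Otherwise $K$ lies in a line $L$, which we write as $\{w=0\}$. We use the homotopy
\[
h_\lambda(z,w)=(\psi_\lambda(z),\lambda w).
\]
If $K$ is compact, all lines through $K$ are orthogonal to $L$, and we take $\psi_\lambda=\mathrm{id}$. If $K$ is an axis, we modify this over the discs of (E2), using coordinates centered at each vertex. We take $\psi_\lambda$ radial, with $|\psi_\lambda(z)|\leq|z|$, equal to $\lambda z$ for $|z|\leq2\eps$ and to $z$ for $|z|\geq3\eps$, and a homeomorphism for $\lambda>0$. Then $h_\lambda$ is $S_K$-equivariant. For $\lambda>0$ it preserves each of the lines $z=0$ and $z+\eps w=0$, as well as its complement. By Lemma \ref{lift}, $X_K$ is homotopy equivalent to the preimage of $S_K\backslash L$. If $K$ is compact, this is a finite branched cover of an open disc, which is homotopy equivalent to a graph. If $K$ is an axis, it is the compact curve in $X$ lying over $K$.

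\smallskip
A compact curve is homotopy equivalent to its normalization with finitely many arcs attached. The proposition follows.
\end{proof}

\section{An aspherical surface with a cuspidal curve}\label{sec_surface}

In this section we prove Theorem \ref{main}. Choose $R$ so large that Lemma \ref{hull} and Proposition \ref{spine} apply, and that $\rho=R-2\kappa-2$ is at least the constant $\rho_0$ of Theorem \ref{fill}. Let $N_1$, $N_2$ and $\sL$ be given by Proposition \ref{cores}. By Lemma \ref{force}(1) and \eqref{mirrors}, there is a multiple $N_3$ of $5N_2$ with the following property.
\begin{enumerate}
\item[($*$)] If the mirrors of two reflections in $\Gamma_{N_3}$ are distinct and within distance $4$, then the line orthogonal to both is an $N_2$-axis.
\end{enumerate}

For $i\in\{0,1,\infty\}$, let $A_i$ be the sum of the straight lines of $\sL$ on which $s=i$. For $i\in\{0,\infty\}$, let $M_i$ be the sum of the tilted lines of type $i$. These are $\Gamma_{N_2}$-invariant divisors on $\B$.

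Let us restrict them to $F$. All mirrors orthogonal to $F$ belong to $\sL$. A tilted line meeting $F$ is attached to it. So by Lemma \ref{cross} it passes through a vertex of its own type, and no other tilted line passes through that vertex. The group $P$ acts transitively on each fiber of $s|_F$. Hence $A_i$ and $M_i$ both cut out on $F$ the reduced fiber $s^{-1}(i)$. On $F$ the function $s$ has simple zeros and poles, and $s-1$ has zeros of order $5$. We set
\[
\begin{array}{lll}
E_1=A_0-A_\infty,\qquad & d_1=3,\qquad & g_1=s,\\
E_2=M_0+A_1, & d_2=2, & g_2=s/(s-1),\\
E_3=M_\infty+A_1, & d_3=2, & g_3=s-1.
\end{array}
\]
Then
\begin{equation}\label{onF}
E_k|_F\equiv\operatorname{div}(g_k|_F)\quad\bmod d_k .
\end{equation}

We need the following result of Stover and Toledo.

\begin{thm}[{\cite[Theorem 1.2]{ST}}]\label{STthm}
Let $G\subset\mathrm{PU}(2,1)$ be a torsion-free cocompact congruence lattice of simple type. Let $\alpha\in H^2(G,\Z)$ lie in the span of the classes of the totally geodesic divisors of $G\backslash\B$. Then for every $d$, the central extension of $G$ by $\Z/d$ defined by the reduction of $\alpha$ is residually finite.
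\end{thm}

So each $E_k$ becomes divisible by $d_k$ on a finite cover. We must find such a cover in which $F$ still has a rational image, and this is where the retraction $\vartheta$ is used.

\begin{prop}\label{roots}
There are a subgroup $\Gamma'\subset\Gamma_{N_3}$ of finite index containing $P$, and $\Gamma'$-invariant meromorphic functions $\varphi_1,\varphi_2,\varphi_3$ on $\B$, such that $\operatorname{div}\varphi_k\equiv E_k$ modulo $d_k$.
\end{prop}

\begin{proof}
We can treat each $k$ separately and intersect the three subgroups, so we drop the index. Choose a meromorphic function $h$ on $\B$ with divisor $E$. Let $\widehat\Gamma$ be the group of pairs $(\gamma,u)$, where $\gamma\in\Gamma_{N_3}$ and $u$ is a holomorphic function on $\B$ with $u^d=(h\circ\gamma)/h$. The product is $(\gamma,u)(\gamma',u')=(\gamma\gamma',(u\circ\gamma')u')$. This is a central extension of $\Gamma_{N_3}$ by $\mu_d$. Over a torsion-free congruence subgroup its class is, up to sign, the reduction of the class of $E$. By Theorem \ref{STthm}, $\widehat\Gamma$ has a normal subgroup $H$ of finite index with $H\cap\mu_d=1$.

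By \eqref{onF}, $h|_F=g\,q^d$ for a meromorphic function $q$ on $F$. For $\gamma\in P$ there is a unique lift $(\gamma,u)$ with $u|_F=(q\circ\gamma)/q$. These lifts form a subgroup $\widehat P\cong P$. Regard $\vartheta$ as a homomorphism on $\widehat\Gamma$, and put
\[
H_1=H\cap\vartheta^{-1}\big(\vartheta(H\cap\widehat P)\big).
\]
By Lemma \ref{gamma}(3), $H_1$ has finite index in $\widehat\Gamma$. It is normalized by $\widehat P$. We claim that the group $\widehat PH_1$ meets $\mu_d$ trivially. Suppose that $xy\in\mu_d$, with $x\in\widehat P$ and $y\in H_1$. Then $\vartheta(x)=\vartheta(y)^{-1}$ lies in $\vartheta(H\cap\widehat P)$. Since $\vartheta$ is injective on $\widehat P$, we get $x\in H$. So $xy\in H\cap\mu_d=1$.

Thus the extension splits over the image $\Gamma'$ of $\widehat PH_1$. The splitting $\gamma\mapsto(\gamma,u_\gamma)$ defines a line bundle on the projective orbifold $\Gamma'\backslash\B$. A nonzero meromorphic section of it is a function $q'$ with $q'\circ\gamma=u_\gamma q'$. We take $\varphi=h/(q')^d$.
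\end{proof}

By Lemma \ref{gamma}(1), $Y=\Gamma'\backslash\B$ is a smooth projective surface. We define $f:X\to Y$ to be the normalization of $Y$ in the field
\[
\C(Y)\big(\varphi_1^{1/3},\varphi_2^{1/2},\varphi_3^{1/2}\big).
\]
The ramification indices of $\B\to Y$ are $1$ and $5$, which are prime to $6$. So $f$ is an abelian cover of degree $12$. It is branched with index $3$ along the images of $A_0$ and $A_\infty$, with index $2$ along the images of $M_0$, $M_\infty$ and $A_1$, and nowhere else. By Lemma \ref{cross}, the mirrors of reflections in $\Gamma'$ meet no other line of $\sL$, and the branch curve is smooth except for nodes where $M_i$ crosses $A_i$. Over such a node, $f$ has the local form
\begin{equation}\label{local}
(\xi,\eta)\mapsto(\xi^2,\eta^3).
\end{equation}
Hence $X$ is a smooth projective surface.

\begin{lemma}\label{curve}
Let $F_0\subset Y$ be the image of $F$. Then $C=f^{-1}(F_0)$ is an irreducible curve whose normalization is the genus two curve $y^2=x^6-1$. Its singularities are four ordinary cusps.
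\end{lemma}

\begin{proof}
Distinct $\Gamma'$-translates of $F$ are disjoint axes, and the stabilizer of $F$ is $P$. So $F_0$ is a smooth rational curve with coordinate $s$. It is transverse to each branch of the branch curve. By \eqref{onF}, the restriction of $f$ over $F_0$ is obtained by extracting the $d_k$-th roots of the $g_k$. These roots generate the field $\C(x,y)$, with $x^6=s$ and $y^2=s-1$. This field has degree $12$ over $\C(s)$, so $C$ is irreducible with the stated normalization.

By transversality, $C$ is smooth except over $s=0$ and $s=\infty$. At these two points $F_0$ passes through a node of the branch curve. Each of them has $12/6=2$ preimages in $X$. By \eqref{local}, the equation of $C$ at each preimage is $\xi^2=c\eta^3+O(\eta^6)$ with $c\neq0$.
\end{proof}

\begin{lemma}\label{genus}
Every irreducible curve in $X$ lying over a line of $\sL$ or over an axis has geometric genus at least two.
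\end{lemma}

\begin{proof}
Let $C_0\subset Y$ be the image of the line or axis $L$. It is the quotient of $L$ by its stabilizer in $\Gamma'$. There is nothing to prove if its genus $g$ is at least $2$. This is the case when $L\in\sL$, because no mirror of a reflection in $\Gamma'$ crosses $L$, so that $L\to C_0$ is unramified.

Let $L$ be an axis, with $g\leq1$. The hyperbolic orbifold $C_0$ has $k$ cone points of order $5$, and its area is $\frac\pi2(2g-2+\frac{4k}5)\leq\frac{2\pi k}5$. A cone disc of radius $2$ has area $\frac\pi5\sinh^22>\frac{2\pi}5$. So $L$ is crossed by two mirrors of reflections in $\Gamma'$ within distance $4$ of each other. They are attached to $L$, hence orthogonal to it. By ($*$), $L$ is an $N_2$-axis. Therefore all mirrors orthogonal to $L$ belong to $\sL$.

Let $d$ be the degree of $s:C_0\to\PP^1$. Since $L$ is a $U(\fp)$-translate of $F$, the zeros and poles of $s$ on $L$ are simple. So there are $2d$ of them on $C_0$, and $A_0$ or $A_\infty$ crosses $C_0$ transversally at each one. Likewise, $A_1$ crosses $C_0$ transversally wherever $s=1$. The normalization of a curve over $C_0$ is a Galois cover of $C_0$. Its ramification index is divisible by $3$ over the $2d$ points, and it is even over $s=1$.

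If $g=1$ or $d\geq2$, the Hurwitz formula gives genus at least two. Suppose that $g=0$ and $d=1$. The double cover defined by $\varphi_2$ is branched over $s=1$, so it has another branch point on $C_0$. This point lies on $M_0$, so it is $s=0$ by Lemma \ref{cross}. In the same way, the double cover defined by $\varphi_3$ is branched over $s=\infty$. The ramification indices are then $6$, $6$ and $2$, and the genus is again at least two.
\end{proof}

We can now prove the main result.

\begin{proof}[Proof of Theorem \ref{main}]
Assertion (3) is Lemma \ref{curve}. The sets $Q_T$ form a $\rho$-separated system for $\Gamma'$, and $f$ is a covering over $Y^\circ$. So $X=f^{-1}(Y^\circ)\cup Z$ is a filling. By Proposition \ref{spine} and Lemma \ref{genus}, each component of $Z$ is homotopy equivalent to a finite wedge of circles and closed surfaces of genus at least two. Such a space is aspherical, and its fundamental group is hyperbolic.

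Let $\gamma\in\Gamma'$ move some point by at most $\rho$. If $\gamma$ has infinite order, it preserves a core by Proposition \ref{cores}(3). If it is nontrivial of finite order, it preserves its mirror, which lies in $\sL$. In both cases it preserves some $Q_T$. Assertions (1) and (2) now follow from Theorem \ref{fill}.
\end{proof}

\section{Aspherical projective manifolds and nef cotangent bundles}\label{sec_conj}

In this section we deduce Corollary \ref{maincor}, and we discuss what remains of the conjectures in \cite{LMW}.

\begin{proof}[Proof of Corollary \ref{maincor}]
Let $j:\widetilde C\to X$ be the normalization of $C$, and let $p_1,\dots,p_4$ be the points over the cusps. The differential of $j$ vanishes exactly at these points, to first order. So $j^*\Omega^1_X$ surjects onto the line bundle $K_{\widetilde C}(-p_1-\dots-p_4)$, which has degree $-2$. Hence $\Omega^1_X$ is not nef.

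The Euler obstruction of a curve at a point is its multiplicity, and $C$ is homeomorphic to $\widetilde C$. Therefore $\chi(C,\Eu_C)=\chi(\widetilde C)+4=2$. The normal cone of the reduced divisor $C$ is a line bundle over $C$, so $\nu_C=-\Eu_C$.

In dimension $n>2$, take the product of $X$ with $n-2$ curves of genus two. It is aspherical and contains a copy of $C$, and the same computations apply.
\end{proof}

\begin{remark}
A K\"ahler metric of nonpositive holomorphic bisectional curvature makes the cotangent bundle nef. So $X$ carries no such metric, although it is aspherical with hyperbolic fundamental group. By a theorem of Kratz \cite{Kr}, the universal cover of $X$ is not a bounded domain in a Stein manifold.
\end{remark}

Nefness bounds the number of cusps of a curve of geometric genus $g$ by $2g-2$. The next result shows that no multiple of this bound holds on aspherical surfaces.

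\begin{prop}\label{elliptic}
There is an aspherical smooth projective surface containing a curve of geometric genus one with an ordinary cusp.
\end{prop}

\begin{proof}
Let $X'$ be the normalization of $Y$ in $\C(Y)(\varphi_1^{1/3},\varphi_2^{1/2})$. As before it is smooth, and it is a cyclic cover of degree $6$. The curve over $F_0$ has ramification indices $6,2,3$ over $s=0,1,\infty$. So it has geometric genus one, and it has a cusp over $s=0$. A cyclic cover of $\PP^1$ with at least three branch points has positive genus. So the proof of Lemma \ref{genus} shows that no curve of $X'$ over an axis or a line of $\sL$ is rational. By Proposition \ref{spine} and Theorem \ref{fill}(1), $X'$ is aspherical.
\end{proof}

\begin{remark}
The characteristic cycle of the intersection complex of $C$ is the sum of the conormal variety of $C$ and the cotangent fibers at the four cusps. These contribute $-2$ and $4$ to its Euler characteristic, which is $2$. So the inequality for perverse sheaves conjectured in \cite[Conjecture 6.2]{LMW} holds for this sheaf, but it does not hold component by component.
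\end{remark}

Corollary \ref{maincor} shows that at least one of Conjectures 6.3 and 6.4 of \cite{LMW} fails for $X$. Our arguments do not decide the second of these, which predicts that an aspherical projective manifold has Stein universal cover. They also leave open the consequences of nefness for the Chern numbers of the surface itself, such as the following (compare \cite{DP}).

\begin{question}
Does every aspherical smooth projective surface satisfy $c_1^2\geq c_2$?
\end{question}

\end{document}
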